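# The Euler scheme has weak order one on path space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a uniformly elliptic SDE with bounded Lipschitz coefficients, in any dimension. We prove that the Wasserstein distance, for the supremum norm, between the law of the solution and the law of its $n$-step Euler scheme is $O(\log n/n)$. This rate is exact for every non-constant $C_b^2$ diffusion matrix. The best general bounds previously known were $n^{-2/3+\varepsilon}$ for smooth coefficients in dimension one, and $n^{-1/2}$ otherwise. Up to logarithms, order one also holds for $C^{1,1}$ delay equations and, on a Poisson grid, for general Lipschitz path-dependent equations. For smooth non-Markovian equations we deduce that the densities converge at rate $n^{-1+\varepsilon}$.

## 1. Introduction

### 1.1 Setting

Let $\mathcal C=C([0,1];\mathbb R^d)$. Write $\operatorname{osc}(x;I)=\sup_{s,t\in I}|x_t-x_s|$ and $\operatorname{mod}(x,\delta)=\sup_{|t-s|\le\delta}|x_t-x_s|$. A pair $(a,b)$ of Borel maps on $[0,1]\times\mathcal C$, with values in the symmetric matrices and in $\mathbb R^d$, is *admissible* if
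$$K^{-1}I\le a\le KI,\qquad |b|\le K,\qquad |a(t,x)-a(t,y)|+|b(t,x)-b(t,y)|\le K\sup_{s\le t}|x_s-y_s|.$$
All coefficients in this paper are admissible. Let $X$ solve
$$dX_t=b(t,X)\,dt+\sigma(t,X)\,dW_t,\qquad \sigma=a^{1/2},\tag{1}$$
from a fixed starting point. Any other factorization $a=\sigma\sigma^*$ gives the same law.

Given a finite grid containing $0$, let $\eta(t)$ be its last point in $[0,t]$. The Euler scheme is the solution of (1) for the admissible pair $a(\eta(t),x)$, $b(\eta(t),x)$. We write $X^n$ for the scheme on the uniform grid of step $1/n$. We write $\widehat X^n$ for the scheme whose grid consists of $0$ and the points of an independent Poisson process of rate $n$.

Let $\mathcal W_p(X,Y)$ be the $p$-Wasserstein distance between the laws of $X$ and $Y$ on $(\mathcal C,\|\cdot\|_\infty)$. In particular, $\mathcal W_1(X,X^n)$ is the largest weak error $|EF(X)-EF(X^n)|$ over all $1$-Lipschitz functionals of the path.

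### 1.2 Previous results

For smooth Markovian equations, the weak error at a fixed time has order one (Talay–Tubaro [TT], Bally–Talay [BT]). For elliptic $\alpha$-Hölder coefficients the known order is $\alpha/2$, up to logarithmic or $\varepsilon$ losses [MP, KM]. This gives at most $1/2$ for Lipschitz coefficients.

Much less is known once the path enters the problem.

**Path-dependent coefficients.** He, Ren and Zhang [HRZ] proved that the densities converge at rate $n^{-\theta/2}$, with $\theta<1$, for elliptic coefficients that are more than twice differentiable. Clément, Kohatsu-Higa and Lamberton [CKL] obtained order one at a fixed time for certain smooth delay equations. Hamaguchi and Taguchi [HT] gave Lévy–Prokhorov bounds for irregular coefficients.

**Path-dependent test functions.** For Markovian equations, the strong error gives $\mathcal W_p(X,X^n)\le Cn^{-1/2}$. Alfonsi, Jourdain and Kohatsu-Higa [AJK1] raised the question of the true order. They proved the bound $n^{-2/3+\varepsilon}$ for $d=1$, $a\in C_b^4$ and $b\in C_b^3$. In [AJK2] they treated time marginals in all dimensions, but could not extend the pathwise bound to $d\ge2$. Clément and Gloter [CG] obtained $\log n/n$ for one-dimensional equations with a linear diffusion coefficient. Orders equal or close to one are known for other schemes, which use derivatives of the coefficients [CMT, D, FL]. Without ellipticity, the Euler rate can be $n^{-1/2}$ [FL, Example 1.7].

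### 1.3 Results

We consider three classes of admissible coefficients.

**(L)** We have $a(t,x)=\mathsf a(x_t,A_t(x))$ and $b(t,x)=\mathsf b(x_t,A_t(x))$, where $\mathsf a,\mathsf b$ are Lipschitz on $\mathbb R^d\times\mathbb R^m$. Here $A$ is a non-anticipative Borel functional whose total variation satisfies
$$\operatorname{Var}(A(x);[s,t])\le K\big(t-s+\operatorname{osc}(x;[s,t])\big).$$
The choice $A_t=t$ gives all Markovian equations with coefficients Lipschitz in time and space. The components of $A$ may also be running maxima, running minima, or time integrals of bounded Lipschitz functions.

**(S)** We have $a(t,x)=\mathsf a(t,\mathbf x_t)$ and $b(t,x)=\mathsf b(t,\mathbf x_t)$, where $\mathbf x_t=(x_{t+v})_{-1\le v\le0}$. The maps $\mathsf a,\mathsf b$ have bounded Lipschitz Fréchet derivatives on $\mathbb R\times C([-1,0];\mathbb R^d)$. For $s\le0$ we set $x_s=x_0+\varphi_s$, with a fixed Lipschitz $\varphi$ such that $\varphi_0=0$.

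**(T)** For $s<t$,
$$|a(t,x)-a(s,x)|+|b(t,x)-b(s,x)|\le K\big(\sqrt{t-s}\,(1+\|x\|_\infty)+\operatorname{mod}(x,t-s)\big).$$

Class (T) contains (L), (S), and the coefficients of the density theorem of [HRZ]. Below, $p\in[1,\infty)$ and $n\ge3$, and constants do not depend on $n$.

**Theorem 1.** *Under (L),*
$$\mathcal W_p(X,X^n)\le C\,\frac{\log n}{n}.$$
*If moreover $a(t,x)=\mathsf a(x_t)$ with $\mathsf a\in C_b^2$ non-constant, then*
$$\liminf_{n\to\infty}\frac n{\log n}\,\mathcal W_1(X,X^n)>0.$$

To my knowledge, order one (up to the logarithm) for Lipschitz coefficients is new even for smooth functions of $X_1$.

**Theorem 2.** *Under (S), $\mathcal W_p(X,X^n)\le C(\log n)^3/n$. Under (T), $\mathcal W_p(X,\widehat X^n)\le C(\log n)^3/n$.*

The uniform grid cannot be used in the second statement. Take $d=1$, $b=0$ and $a(t)=5+\sum_{k\ge0}2^{-k/2}\cos(2\pi2^kt)$. This satisfies (T), but for $n=2^m$ the variances of $X_1$ and $X^n_1$ differ by a constant times $n^{-1/2}$.

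Following [KS, HRZ], call the coefficients *smooth* if, for each $m$, their $m$-th derivatives in the path variable are represented by measures on $[0,t]^m$ that are continuous in $x$ and have total variation bounded uniformly in $(t,x)$.

**Corollary 3.** *In each case of Theorems 1 and 2, the solution and the scheme have densities $\mathfrak p$ and $\mathfrak p_n$ at time $1$. For every $\varepsilon>0$ and $0\le\beta<1$,*
$$\|\mathfrak p_n-\mathfrak p\|_{C^\beta}\le Cn^{-(1-\beta)/2+\varepsilon}.$$
*If the coefficients are smooth, then $\|\mathfrak p_n-\mathfrak p\|_{C^\beta}\le Cn^{-1+\varepsilon}$ for every $\beta\ge0$.*

These results come from a general stability estimate, which needs no regularity in time. Let $(a^0,b^0)$ and $(a^1,b^1)$ be admissible. Let $X^\theta$ solve (1) for the pair $(1-\theta)(a^0,b^0)+\theta(a^1,b^1)$, and put
$$Q^\theta_t=\int_0^t(a^1-a^0)(u,X^\theta)\,du,\qquad B^\theta_t=\int_0^t(b^1-b^0)(u,X^\theta)\,du.$$
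Let $|\cdot|_{1/2}$ be the $\frac12$-Hölder seminorm on $[0,1]$.

**Theorem 4.** *Let $p\ge2$, and define $\epsilon$ by $\epsilon^{4p}=\int_0^1E\big(|Q^\theta|_{1/2}+\|B^\theta\|_\infty\big)^{4p}d\theta$. Then*
$$\mathcal W_p(X^0,X^1)\le C(p,d,K)\,\epsilon\log(2+1/\epsilon).$$

Synchronous coupling measures a perturbation of the covariance in $L^2(dt)$. Theorem 4 measures it in the weaker norm $C^{-1/2}(dt)$. This half derivative is what turns order $1/2$ into order one.

The key step is an exact identity. It allows a perturbation of the covariance to be averaged over a time interval and postponed to the next one, at a small transport cost. We apply it at all dyadic scales, in the spirit of [KMT], until the perturbation has left $[0,1]$. We also use rotations of the Brownian motion, as in [CMT], and the Hopf–Lax duality argument of [Ku].

## 2. The stability estimate

Fix $n\ge3$. Put $h=1/n$, $L=\log n$ and $\ell_j=2^jh$, and let $J$ be the least integer with $\ell_J\ge1$. From now on, *grid points* are points of $h\mathbb Z$. We write $\|\cdot\|_r$ for the $L^r(\Omega)$ norm and $N_r(Y)=\|\sup_{0\le t\le1}|Y_t|\|_r$. For a function $f$ on $\mathbb R$, let
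$$\omega_j(f,t)=\operatorname{osc}(f;[t-3\ell_j,t+3\ell_j]),\qquad [f]=\sup_{0\le t\le1}\Big(\sum_{j=0}^J\frac{\omega_j(f,t)^2}{\ell_j}\Big)^{1/2}.$$
Continuous processes are extended as constants outside their interval of definition, and $\mathcal F_s=\mathcal F_0$ for $s<0$.

Call a continuous adapted process $f$ *$\kappa$-subgaussian* if, for all grid points $s<t$,
$$E\Big[\exp\frac{\operatorname{osc}(f;[s,t])^2}{\kappa^2(t-s)}\,\Big|\,\mathcal F_s\Big]\le2.$$
Stochastic integrals of bounded processes are $C$-subgaussian. So are Itô processes on $[0,1]$ with bounded coefficients.

**Lemma 5.** *If $f$ is $\kappa$-subgaussian, then $\|[f]\|_r\le C_r\kappa\sqrt L$ for all $r<\infty$.*

*Proof.* Fix a grid point $t_0\in[0,1]$. The points $t_0$ and $t_0\pm4\ell_i$, for $0\le i\le J$, delimit $2(J+1)$ non-overlapping intervals $I_i^\pm$ with $|I_i^\pm|\le4\ell_i$. Put $z_i^\pm=\operatorname{osc}(f;I_i^\pm)/|I_i^\pm|^{1/2}$. For $t\in[t_0,t_0+h)$,
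$$\ell_j^{-1/2}\omega_j(f,t)\le2\sum_{i\le j}2^{(i-j)/2}(z_i^++z_i^-).$$
Young's convolution inequality gives $\sum_j\omega_j(f,t)^2/\ell_j\le C\sum_{i,\pm}(z_i^\pm)^2$. By successive conditioning,
$$E\exp\Big(\kappa^{-2}\sum_{i,\pm}(z_i^\pm)^2\Big)\le4^{J+1}\le16n^2.$$
Summing over $t_0$ gives $E\exp([f]^2/(C\kappa^2))\le32n^3$, and the claim follows. ∎

**Proposition 6.** *Let $p\ge2$ and $r=4p$. For each $\theta$, write $q_t=(a^1-a^0)(t,X^\theta)1_{[0,1)}(t)$, $Q=Q^\theta$, and*
$$\epsilon_\theta=\sqrt h\,\sup_t\|q_t\|_r+\sup_{s<t\text{ in }h\mathbb Z}\frac{\|Q_t-Q_s\|_r}{\sqrt{t-s}}+\frac{\sqrt h\,N_r(q)+\|[Q]\|_r}{\sqrt L}.$$
*Then*
$$\mathcal W_p(X^0,X^1)^p\le C(p,d,K)\int_0^1\big(L\epsilon_\theta+N_p(B^\theta)\big)^p\,d\theta.$$

The proof has six steps. Its constants depend only on $p,d,K$.

### Step 1. Reduction to smooth cylindrical coefficients

Let $\iota(y_0,\dots,y_{m-1})$ be the piecewise linear path that is constant on $[0,1/m]$ and equals $y_k$ at time $(k+1)/m$. Let the $z_k$ be independent, with a smooth density supported in the ball of radius $1/m$. Replace each coefficient $f(t,x)$ by
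$$f_m(t,x)=Ef\big(t,\iota((x_{k/m}+z_k)_{k<m})\big).$$

The new pairs are admissible with the same $K$. Each $f_m(t,\cdot)$ is a smooth function of the values $x_{k/m}$ with $k/m\le t$, and its derivatives are bounded uniformly in $t$. Moreover,
$$|f_m-f|(t,x)\le K\big(1/m+\operatorname{mod}(x,2/m)\big).$$
By the Burkholder–Davis–Gundy (BDG) and Gronwall inequalities, the corresponding $X^\theta$, $q$ and $B^\theta$ converge in $N_r$ as $m\to\infty$, uniformly in $\theta$. Hence both sides of the claimed inequality converge.

We may therefore assume that the coefficients have this form. Then $X^\theta$ is smooth in the Malliavin sense and is $C^1$ in $\theta$ in every $L^r$. For $t>1$, set $a^i=I$ and $b^i=0$.

### Step 2. The velocity in $\theta$

Fix $\theta$. Write $X=X^\theta$ and $\epsilon=\epsilon_\theta$, and let $\sigma_t,b_t$ be the coefficients along $X$. Let $\sigma_t'[y]$ and $b_t'[y]$ be their derivatives in the direction of a path $y$. These involve only finitely many values of $y$, so they make sense for discontinuous $y$. They are bounded by $C\sup_{u\le t}|y_u|$ and vanish for $t>1$.

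For an adapted càdlàg process $V$, let $Y=\mathcal JV$ solve
$$Y_t=V_t+\int_0^t\sigma_u'[Y]\,dW_u+\int_0^tb_u'[Y]\,du.$$
By BDG and Gronwall,
$$N_p(\mathcal JV)\le CN_p(V),\qquad N_r(\mathcal JV)\le CN_r(V).\tag{2}$$
For an adapted process $u$ with moments of all orders, the Malliavin derivative $D_uX_t=\int D_sX_t\,u_s\,ds$ is given by
$$D_uX=\mathcal J\Big(\int_0^\cdot\sigma_su_s\,ds\Big).\tag{3}$$

A *test functional* is a map $F(x)=f(x_{t_1},\dots,x_{t_N})$ with $t_i\in[0,1]$ and $f\in C_b^\infty$. For random paths $Y,\tilde Y$, not necessarily adapted, write
$$Y\simeq\tilde Y\quad\text{if}\quad E\,F'(X)[Y]=E\,F'(X)[\tilde Y]\ \text{ for every test functional }F.$$
Our goal is to find a small path $\mathcal V\simeq\partial_\theta X$.

Let $\dot\sigma$ be the partial derivative of the diffusion coefficient in $\theta$. Then $\dot\sigma\sigma+\sigma\dot\sigma=q$ and $\partial_\theta X=\mathcal J(\int\dot\sigma\,dW+B^\theta)$. We have
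$$\dot\sigma=\tfrac12q\sigma^{-1}+\sigma O,\qquad O=\tfrac12(\sigma^{-1}\dot\sigma-\dot\sigma\sigma^{-1}),$$
and $O$ is antisymmetric. The law of the equation with diffusion coefficient $\sigma e^{\alpha O}$ does not depend on $\alpha$. Differentiating at $\alpha=0$ gives $\mathcal J(\int\sigma O\,dW)\simeq0$. Therefore
$$\partial_\theta X\simeq\tfrac12\mathcal J\Big(\int_0^\cdot q\,dM\Big)+\mathcal JB^\theta,\qquad M_t=\int_0^t\sigma_u^{-1}\,dW_u.\tag{4}$$

### Step 3. The postponement identity

Let $I=[s,s+\ell)$ and $I'=[s+\ell,\tau)$, where $\tau=s+2\ell$. Let $g$ be a bounded, adapted, Malliavin-smooth process with values in the symmetric matrices. Put
$$\bar g=\frac1\ell\int_Ig_u\,du,\qquad V_t=\int_0^t(g1_I-\bar g1_{I'})\,dM.$$
We now find a path equivalent to $\mathcal JV$. With $(e_i)$ the standard basis, define
$$\xi=\int_Ig\,dM,\qquad\zeta=\frac{M_\tau-M_{s+\ell}}\ell,\qquad\rho_t=\frac{|I'\cap[0,t]|}\ell,$$
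$$Y^i=\mathcal J\Big(\int_0^\cdot g_ue_i1_I(u)\,du\Big),\qquad Z=\sum_i\zeta^iY^i,$$
$$c_t=\frac1\ell\sum_i\int_{I'\cap[0,t]}\sigma_u'[Y^i]\,\sigma_u^{-1}e_i\,du.$$

**Claim.** $\mathcal J(\rho\xi+c)\simeq Z$.

Consider the adapted directions $u^i=\sigma^{-1}ge_i1_I$ and $v^i=\ell^{-1}\sigma^{-1}e_i1_{I'}$. Since $g$ and $\sigma$ are symmetric, their Itô integrals are $\xi^i$ and $\zeta^i$. For $G=F(X)$, Malliavin duality gives
$$E[\xi^iD_{v^i}G]=E\big[D^2G(u^i,v^i)+\langle DG,D_{u^i}v^i\rangle\big],$$
$$E[\zeta^iD_{u^i}G]=E\big[D^2G(v^i,u^i)+\langle DG,D_{v^i}u^i\rangle\big].$$
The second derivative is symmetric, and $D_{v^i}u^i=0$ because $I$ precedes $I'$. Subtracting, we get
$$\xi^iD_{v^i}X-D_{w^i}X\simeq\zeta^iD_{u^i}X,\qquad w^i=D_{u^i}v^i.$$

By (3), $D_{u^i}X=Y^i$. Hence $w^i=-\ell^{-1}\sigma^{-1}\sigma'[Y^i]\sigma^{-1}e_i1_{I'}$. This process is adapted, so $\sum_iD_{w^i}X=-\mathcal Jc$. Finally, $\xi$ is $\mathcal F_{s+\ell}$-measurable and $\rho$ vanishes up to time $s+\ell$, so $\sum_i\xi^iD_{v^i}X=\mathcal J(\rho\xi)$. The claim follows by summing over $i$.

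The path $Z$ vanishes before $s$. Split it into $Z^-=Z1_{[s,\tau)}$ and $Z^+=Z1_{[\tau,\infty)}$. Since $\zeta$ is $\mathcal F_\tau$-measurable, $Z^+$ is adapted. The equations for the $Y^i$ after time $\tau$ give
$$Z^+=\mathcal J(Z_\tau1_{[\tau,\infty)}+T),\qquad T_t=\int_0^t1_{\{u\ge\tau\}}\big(\sigma_u'[Z^-]\,dW_u+b_u'[Z^-]\,du\big).$$
Put
$$R_t^i=\int_s^t\sigma_u'[Y^i]\,dW_u,\qquad\tilde R_t^i=\int_s^tb_u'[Y^i]\,du.$$
Then $Z_\tau=\ell\bar g\zeta+\sum_i\zeta^i(R_\tau^i+\tilde R_\tau^i)$. On the other hand, $V_t-\rho_t\xi=-\ell\bar g\zeta$ for $t\ge\tau$.

By the claim, $\mathcal JV\simeq\mathcal J(V-\rho\xi-c)+Z^-+Z^+$. The two terms $\ell\bar g\zeta$ cancel, and we obtain
$$\boxed{\ \mathcal JV\simeq Z^-+\mathcal J\big(H+\Gamma1_{[\tau,\infty)}+T\big),\ }\tag{5}$$
where
$$H=(V-\rho\xi-c)1_{[s,\tau)},\qquad\Gamma=\Gamma'+\Gamma'',$$
$$\Gamma'=\sum_i\zeta^iR_\tau^i-c_\tau,\qquad\Gamma''=\sum_i\zeta^i\tilde R_\tau^i.$$
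By the Itô isometry and the definition of $c$,
$$E[\Gamma'\mid\mathcal F_s]=0.\tag{6}$$

### Step 4. Iteration over scales

Set $q^0=q$. For $0\le j\le J$ and $k\in\mathbb Z$, define
$$q_t^{j+1}=\frac1{\ell_j}\int_{(k-1)\ell_j}^{k\ell_j}q_u^j\,du,\qquad t\in[k\ell_j,(k+1)\ell_j).$$
Since $\ell_J\ge1$, we have $q^{J+1}=0$ on $[0,1)$.

For $j\ge1$, induction shows that on each interval $[k\ell_{j-1},(k+1)\ell_{j-1})$, the process $q^j$ equals the average of $q$ over that interval shifted back by $\ell_j-h$. The definition of $\epsilon$ therefore gives
$$\|q_t^j\|_r\le C\epsilon\ell_j^{-1/2},\qquad0\le j\le J.\tag{7}$$

A *block* is a pair $(j,k)$ with $0\le j\le J$ and $0\le k\ell_j<1$. Apply Step 3 to each block, with $\ell=\ell_j$, $s=k\ell_j$ and $g=q^j$. On $[0,1]$, the sum $\sum_{j,k}V_{jk}$ telescopes to $\int q\,dM$. By (4) and (5),
$$\partial_\theta X\simeq\mathcal V:=\frac12\sum_{j,k}Z_{jk}^-+\mathcal J\Big(B^\theta+\frac12\sum_{j,k}\big(H_{jk}+\Gamma_{jk}1_{[\tau_{jk},\infty)}+T_{jk}\big)\Big).\tag{8}$$

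### Step 5. Estimate of $\mathcal V$

In a block with $\ell=\ell_j$, (2) and (7) give $N_r(Y^i)\le C\epsilon\sqrt\ell$. With suprema taken over $[s,\tau]$, BDG gives
$$\begin{aligned}\|\zeta\|_r&\le C\ell^{-1/2},&\|\sup|c|\|_r&\le C\epsilon\ell^{1/2},\\ \|\sup|R^i|\|_r&\le C\epsilon\ell,&\|\sup|\tilde R^i|\|_r&\le C\epsilon\ell^{3/2}.\end{aligned}\tag{9}$$
There are at most $2/\ell_j$ blocks at level $j$, and at most $CL$ levels.

*The jumps.* By (9), $\|\Gamma'\|_p\le C\epsilon\sqrt\ell$ and $\|\Gamma''\|_p\le C\epsilon\ell$. Fix $j$. By (6), the $\Gamma_{jk}'$ with $k$ even are martingale differences, and so are those with $k$ odd. Burkholder's inequality for $\Gamma'$ and the triangle inequality for $\Gamma''$ bound the contribution of level $j$ by $C\epsilon$. Thus
$$N_p\Big(\sum_{j,k}\Gamma_{jk}1_{[\tau_{jk},\infty)}\Big)\le C\epsilon L.\tag{10}$$

*The local terms.* We show that
$$U:=\sup_{0\le t\le1}\sum_{j,k}\big(|Z_{jk}^-(t)|+|H_{jk}(t)|\big)\quad\text{satisfies}\quad\|U\|_p\le C\epsilon L.\tag{11}$$
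For each $t$, at most two blocks per level contribute. In one block, for $t\in[s,\tau)$,
$$|Z_t^-|+|H_t|\le C\Big(|\zeta|\int_I|g_u|\,du+\sup_{u\in I}\Big|\int_s^ug\,dM\Big|\Big)+\mathcal E,\tag{12}$$
where $\mathcal E=|\zeta|\sum_i\sup|R^i+\tilde R^i|+\sup|c|$.

By (9), $\|\mathcal E\|_p\le C\epsilon\sqrt\ell$. Since $p\ge2$,
$$\|\max_k\mathcal E_{jk}\|_p\le C\epsilon\ell_j^{1/2-1/p}\le C\epsilon.$$
So the terms $\mathcal E$ contribute at most $C\epsilon L$ to $\|U\|_p$.

For $j\ge1$, the process $g=q^j$ is constant on each half of $I$. Its two values are averages of $q$ over subintervals of $[s-\ell_j,s+\ell_j]$ of length $\ell_j/2$. Hence $|g|\le2\omega_j(Q,t)/\ell_j$ on $I$, and the bracket in (12) is at most $C\omega_j(Q,t)\omega_j(M,t)/\ell_j$. By Cauchy–Schwarz, these brackets sum to at most $C[Q][M]$. Lemma 5 gives $\|[M]\|_r\le C\sqrt L$, and $\|[Q]\|_r\le\epsilon\sqrt L$ by definition. Thus $\|[Q][M]\|_p\le C\epsilon L$.

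For $j=0$, put $q^*=\sup_t|q_t|$. Then $\|q^*\|_r\le y_0:=\epsilon\sqrt{L/h}$. The first term in the bracket is at most $\sqrt h\,q^*[M]$, whose $L^p$ norm is at most $C\epsilon L$. The second is at most
$$\Xi(q)=\max_{0\le k<n}\ \sup_{0\le u\le h}\Big|\int_{kh}^{kh+u}q\,dM\Big|.$$
On $\{q^*\le y\}$ we have $\Xi(q)=\Xi(q1_{\{|q|\le y\}})$. By the exponential martingale inequality, the latter variable has $L^{2p}$ norm at most $Cy\sqrt{hL}$. Also $P(q^*>2^iy_0)\le2^{-4pi}$. Decomposing according to the dyadic size of $q^*$ and using Hölder's inequality, we get
$$\|\Xi(q)\|_p\le C\sum_{i\ge0}2^iy_0\sqrt{hL}\;2^{-2i}\le C\epsilon L.$$
This proves (11).

*The terms $T$.* At time $u\le1$, the integrands of $\sum_{j,k}T_{jk}$ are $\sigma_u'$ and $b_u'$ applied to the path $\sum_{\tau_{jk}\le u}Z_{jk}^-$. They are adapted and bounded by $CU$. By BDG, $N_p(\sum T_{jk})\le C\epsilon L$.

Combining this with (2), (8), (10) and (11), we obtain
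$$N_p(\mathcal V)\le\Lambda_\theta:=C\big(L\epsilon_\theta+N_p(B^\theta)\big).\tag{13}$$

### Step 6. From velocity to distance

Let $\mu_\theta$ be the law of $(X^\theta_{i/N})_{0\le i\le N}$ on $(\mathbb R^d)^{N+1}$. Give this space the maximum norm $|\cdot|$, with dual norm $|\cdot|_*$, and let $p'=p/(p-1)$. By (8) and (13), for $f\in C_b^\infty$,
$$\Big|\frac d{d\theta}\mu_\theta(f)\Big|\le\Lambda_\theta\,\mu_\theta\big(|\nabla f|_*^{p'}\big)^{1/p'}.\tag{14}$$

For bounded Lipschitz $f$, put $f_0=f$ and
$$f_\theta(x)=\inf_y\Big\{f(y)+\frac{|x-y|^p}{p\,\theta^{p-1}}\Big\}.$$
This function is bounded and Lipschitz in $(\theta,x)$. It satisfies $f_{\theta+\delta}(x+\delta v)\le f_\theta(x)+\delta|v|^p/p$ for all $v$ and $\delta>0$. Hence
$$\partial_\theta f_\theta+|\nabla f_\theta|_*^{p'}/p'\le0\quad\text{a.e.}$$

By convexity, this inequality is preserved by mollification in $(\theta,x)$, using a one-sided kernel in $\theta$. For the mollified function $\tilde f$, (14) and Young's inequality give $\frac d{d\theta}\mu_\theta(\tilde f_\theta)\le\Lambda_\theta^p/p$. Integrating and removing the mollification,
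$$\mu_1(f_1)-\mu_0(f)\le\frac1p\int_0^1\Lambda_\theta^p\,d\theta.$$
By Kantorovich duality, the $p$-th power of the $p$-Wasserstein distance between $\mu_0$ and $\mu_1$ is at most $\int_0^1\Lambda_\theta^p\,d\theta$. Piecewise linear interpolation is an isometry into $\mathcal C$. Letting $N\to\infty$ proves Proposition 6. ∎

**Proof of Theorem 4.** We have $|q|\le C$ and $[Q]^2\le6(J+1)|Q|_{1/2}^2$. Hence $\epsilon_\theta\le C(\sqrt h+\||Q^\theta|_{1/2}\|_r)$. With $\epsilon$ as in Theorem 4, Proposition 6 gives
$$\mathcal W_p(X^0,X^1)\le C(\epsilon+n^{-1/2})\log n\qquad\text{for every }n\ge3.\tag{15}$$
Take $n=3+\lceil\epsilon^{-2}\rceil$, or let $n\to\infty$ if $\epsilon=0$. ∎

## 3. Upper bounds for the Euler scheme

We may assume $p\ge2$. Let $(a^0,b^0)=(a,b)$, and let $(a^1,b^1)$ be the Euler coefficients. In this section $X$ stands for $X^\theta$, and all estimates are uniform in $\theta$. For an entry $f$ of $a$ or $b$, put
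$$\Delta_t=f(t,X)-f(\eta(t),X),\qquad\Phi_t=\int_0^t\Delta_u\,du.$$
Every entry of $Q^\theta$ or $B^\theta$ has the form $-\Phi$.

### 3.1 The upper bound in Theorem 1

We approximate $\Phi$ by a martingale, using an explicit solution of a Poisson equation. Let $\gamma_u=N(0,uI)$.

**Lemma 7.** *There is a signed measure $\nu$ on $\mathbb R^d$ with $\int(1+|y|)\,|\nu|(dy)<\infty$ and*
$$\nu*(\gamma_1-\delta_0)=\int_0^1(\gamma_u-\delta_0)\,du.$$

*Proof.* With $z=|\xi|^2/2$, the identity holds if
$$\hat\nu(\xi)=1+m(\xi),\qquad m(\xi)=\frac1{e^z-1}-\frac1z.$$
The function $m$ is real, even and smooth, including at $0$. It satisfies $|\partial^\alpha m(\xi)|\le C_\alpha(1+|\xi|)^{-2-|\alpha|}$. In a smooth dyadic decomposition of $m$, the $j$-th piece therefore has inverse Fourier transform bounded by $C2^{-2j}2^{jd}(1+2^j|y|)^{-d-2}$. These bounds are summable in $L^1((1+|y|)dy)$. ∎

**Lemma 8.** *Under (L), on the uniform grid, $\Phi$ is $Ch$-subgaussian.*

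*Proof.* Write $f(t,x)=\mathsf f(x_t,A_t(x))$ and $A_t=A_t(X)$. Put
$$t_k=kh,\qquad E_k=E[\,\cdot\mid\mathcal F_{t_k}],\qquad S_k=a(t_k,X)^{1/2},\qquad o_k=h+\operatorname{osc}(X;[t_k,t_{k+1}]).$$
By (L), $|S_{k+1}-S_k|\le Co_k$, and the diffusion coefficient of $X$ on $[t_k,t_{k+1}]$ differs from $S_k$ by at most $Co_k$. Hence
$$E_k\big|X_u-X_{t_k}-S_k(W_u-W_{t_k})\big|\le Ch,\qquad u\in[t_k,t_{k+1}].\tag{16}$$
Define
$$G_k(\alpha)=\int\mathsf f(X_{t_k}+\sqrt h\,S_ky,\alpha)\,\nu(dy),$$
$$D_k=\int_{t_k}^{t_{k+1}}\big(\mathsf f(X_u,A_{t_k})-\mathsf f(X_{t_k},A_{t_k})\big)\,du-h\big(G_{k+1}(A_{t_k})-G_k(A_{t_k})\big).$$
Then $|D_k|\le Cho_k$.

To compute $E_kD_k$, replace $X_u$ by $X_{t_k}+S_k(W_u-W_{t_k})$ for $u\in[t_k,t_{k+1}]$, and replace $S_{k+1}$ by $S_k$. By (16) and the bound $\sqrt h\,E_ko_k\le Ch$, the error is $O(h^2)$. With $\phi(y)=\mathsf f(X_{t_k}+\sqrt h\,S_ky,A_{t_k})$, what remains is
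$$h\int_0^1(\gamma_u-\delta_0)(\phi)\,du-h\big(\nu*(\gamma_1-\delta_0)\big)(\phi)=0.$$
So $|E_kD_k|\le Ch^2$.

Let $s=t_i<t$ be grid points in $[0,1]$. The terms $hG_k$ telescope, up to an error $Ch\operatorname{Var}(A;[s,t])$. Freezing $A$ on each cell costs the same amount. The boundary terms of the telescoping sum, and an incomplete last cell, are bounded by $Ch(t-s+\operatorname{osc}(X;[s,t]))$. Therefore
$$\operatorname{osc}(\Phi;[s,t])\le Ch\big(t-s+\operatorname{osc}(X;[s,t])\big)+2\max_{s\le t_l\le t}\Big|\sum_{i\le k<l}(D_k-E_kD_k)\Big|.$$

Since $X$ is $C$-subgaussian, the bound $|D_k|\le Cho_k$ gives $E_ke^{\lambda(D_k-E_kD_k)}\le e^{C\lambda^2h^3}$ for all real $\lambda$. By the exponential maximal inequality, the last term above has Gaussian tails at scale $Ch\sqrt{t-s}$, conditionally on $\mathcal F_s$. So does the first term. ∎

On $[t_k,t_{k+1})$ we have $|q|\le Co_k$. Hence $\|q_t\|_r\le C\sqrt h$ and $N_r(q)\le C\sqrt{hL}$. Together with Lemmas 5 and 8, this gives $\epsilon_\theta\le Ch$ and $N_p(B^\theta)\le Ch$. Proposition 6 now gives the upper bound in Theorem 1. ∎

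### 3.2 Proof of Theorem 2

Say that a bound holds *with high probability* if, for every $R$, it holds with some constant $C_R$ outside an event of probability at most $n^{-R}$. We will show that, with high probability,
$$\sup_t|\Delta_t|\le C\sqrt h\,L,\qquad|\Phi_t-\Phi_s|\le ChL^2\sqrt{t-s}\ \text{ for all grid points }s<t.\tag{17}$$

These bounds imply $|\Phi|_{1/2}\le ChL^2$ with high probability. Since $|\Phi|_{1/2}\le C$ always, we get $\||\Phi|_{1/2}\|_r\le ChL^2$. Then (15), with $n^2$ in place of $n$, gives the bound $ChL^3$. For the Poisson grid, apply (15) conditionally on the grid and average, using the convexity of $\mathcal W_p^p$.

It remains to prove (17). The exponential martingale inequality and a union bound show that, with high probability,
$$\|X\|_\infty\le C\sqrt L,\qquad\operatorname{mod}(X,\delta)\le C\sqrt{L\delta}\ \text{ for all }\delta\ge n^{-3}.\tag{18}$$

**Class (S), uniform grid.** Put $\Theta_u=(u,\mathbf X_u)$, so that $f(u,X)=\mathsf f(\Theta_u)$. For an interval $I=[s,t]$ with grid endpoints, let $P(I)=\int_I(\Theta_u-\Theta_{\eta(u)})\,du$. For each lag $v\in[-1,0]$,
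$$\int_I(X_{u+v}-X_{\eta(u)+v})\,du=\int_I(\eta(u)+h-u)\,d_uX_{u+v}.$$
The integrand on the right is deterministic and bounded by $h$. Take a union bound over $I$ and over $v\in n^{-3}\mathbb Z$, and use (18) for the other lags. With high probability,
$$\|P(I)\|\le Ch\sqrt{L|I|}\quad\text{for all such }I.$$

Put $\Sigma(I)=\mathsf f'(\Theta_s)[P(I)]$, so that $|\Sigma(I)|\le Ch\sqrt{L|I|}$. If $I$ is cut at a grid point $u$ into a left part $I_1$ and a right part $I_2$, then by (18)
$$|\Sigma(I)-\Sigma(I_1)-\Sigma(I_2)|=\big|(\mathsf f'(\Theta_s)-\mathsf f'(\Theta_u))[P(I_2)]\big|\le ChL|I|.$$
On a single cell $I$, Taylor's formula gives $|\int_I\Delta-\Sigma(I)|\le ChL|I|$. Any $I$ is reduced to single cells by $O(L)$ rounds of bisection. Hence
$$|\Phi_t-\Phi_s|\le Ch\sqrt{L(t-s)}+ChL^2(t-s).$$
Also $|\Delta|\le C\sqrt{hL}$ by (18). This proves (17).

**Class (T), Poisson grid.** Let $\Pi$ be the Poisson counting process and $\tilde\Pi_t=\Pi_t-nt$. We work in the filtration generated by $W$ and $\Pi$. The process $F_t=f(t,X)$ is adapted and continuous, and $F_{\eta(t)}$ jumps by $\Delta_{u-}$ at each Poisson point $u$. Therefore
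$$\Phi_t-\Phi_s=h(F_{\eta(t)}-F_{\eta(s)})-h\int_{(s,t]}\Delta_{u-}\,d\tilde\Pi_u.\tag{19}$$

With high probability, $\sup_t(t-\eta(t))\le ChL$. Then (T) and (18) give $\sup|\Delta|\le y:=C\sqrt h\,L$, and
$$|F_{\eta(t)}-F_{\eta(s)}|\le C\sqrt{L(t-s)}+2y.$$

The martingale $\int\Delta_{u-}1_{\{|\Delta_{u-}|\le y\}}\,d\tilde\Pi_u$ has jumps bounded by $y$. Its predictable quadratic variation on $(s,t]$ is at most $ny^2(t-s)$. By Bernstein's inequality for martingales and a union bound, with high probability all its increments between points of $h\mathbb Z\cap[0,1]$ are at most
$$C\big(y\sqrt{nL(t-s)}+yL\big)\le CL^2\sqrt{t-s}.$$
Inserting these bounds in (19) proves (17). ∎

## 4. The lower bound in Theorem 1

Here $X$ is again the solution of (1), and $\sigma=\mathsf a^{1/2}$ is a function on $\mathbb R^d$. As in the classical lower bounds for strong approximation of random walks, we test the largest increment.

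**Choice of a direction.** Let $g=\mathsf a^{-1}$. For a unit vector $e$, put
$$c(x,e)=e\cdot\sigma(x)^{-1}(\partial_v\sigma)(x)e=-\tfrac12\,v\cdot(\partial_vg)(x)v,\qquad v=\sigma(x)e.$$
We claim that $c\not\equiv0$. Otherwise $v\cdot g(x+tv)v$ is constant in $t$ for all $x,v$. For fixed $y,v$ and $w=v-y/R$, this gives
$$w\cdot g(y)w=w\cdot g(Rv)w,\qquad v\cdot g(Rv)v=v\cdot g(0)v.$$
Since $g$ is bounded, letting $R\to\infty$ yields $v\cdot g(y)v=v\cdot g(0)v$. So $\mathsf a$ is constant, a contradiction.

Since $c$ is odd in $e$, we can fix $e$ so that $\chi=\max(c(\cdot,e),0)$ is not identically zero. The function $\chi$ is bounded and Lipschitz. Choose orthonormal coordinates with $e_1=e$.

**The functional.** Let $\operatorname{pr}$ be the projection onto the closed unit ball, let $t_k=kh$, and fix $\delta\in(0,1/4)$. Define
$$z_k(x)=e\cdot\sigma(x_{t_k})^{-1}\operatorname{pr}(x_{t_{k+1}}-x_{t_k}),\qquad F_n(x)=\chi(x_{1/2})\max_{k:\,t_k\in[1/2,\,1/2+\delta]}z_k(x).$$
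The Lipschitz constant of $F_n$ is bounded uniformly in $n$.

Put $\xi_k=W^1_{t_{k+1}}-W^1_{t_k}$ and $I_k^{ij}=\int_{t_k}^{t_{k+1}}(W_u^i-W_{t_k}^i)\,dW_u^j$. The Itô–Taylor expansion gives
$$z_k(X^n)=\xi_k+r_k,\qquad z_k(X)=\xi_k+\sum_{i,j}c_{ij}(X_{t_k})I_k^{ij}+r_k',$$
with bounded functions $c_{ij}$ and $c_{11}=c(\cdot,e)$.

The remainders satisfy $E\max_k(|r_k|+|r_k'|)\le Ch$. Indeed, the drift contributes $O(h)$, and the projection is active with exponentially small probability. The remaining terms have $L^2$ norm $O(h^{3/2})$, so their maximum over $k$ has $L^2$ norm $O(h)$.

Let $k^*$ maximize $\xi_k$ over the indices appearing in $F_n$. Standard estimates for Gaussian maxima give $\xi_{k^*}^2/(2hL)\to1$ in $L^1$. Also $I_k^{11}=(\xi_k^2-h)/2$. For the other iterated integrals,
$$E|I_{k^*}^{ij}|\le Ch\sqrt L,\qquad(i,j)\ne(1,1).$$
To see this, condition on $W^1$, which determines $k^*$. For $j\ne1$, the variable $I_k^{1j}$ is then centered Gaussian with variance at most $h\operatorname{mod}(W^1,h)^2$, and $I_k^{j1}=\xi_k(W^j_{t_{k+1}}-W^j_{t_k})-I_k^{1j}$. The remaining integrals are independent of $W^1$ and have $L^2$ norm $O(h)$.

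The strong error bound $\|X_{1/2}-X^n_{1/2}\|_2\le C\sqrt h$ gives
$$E\big|(\chi(X_{1/2})-\chi(X^n_{1/2}))\,\xi_{k^*}\big|\le Ch\sqrt L.$$
Bound the maximum in $F_n(X)$ from below by its term of index $k^*$. The estimates above give
$$EF_n(X)-EF_n(X^n)\ge\tfrac12E\big[\chi(X_{1/2})\,c(X_{t_{k^*}},e)\,\xi_{k^*}^2\big]-Ch\sqrt L.$$
Consequently,
$$\liminf_{n\to\infty}\frac{EF_n(X)-EF_n(X^n)}{hL}\ge E\Big[\chi(X_{1/2})\min_{1/2\le t\le1/2+\delta}c(X_t,e)\Big].$$

As $\delta\to0$, the right side tends to $E\chi(X_{1/2})^2$. This is positive, because $X_{1/2}$ has full support by ellipticity, the support theorem and Girsanov's theorem. Fixing $\delta$ small completes the proof of Theorem 1. ∎

## 5. Proof of Corollary 3

Choose a real Schwartz function $\phi$ whose Fourier transform equals $1$ on the unit ball and vanishes outside the ball of radius $2$. For $j\ge0$, put
$$\phi_j=2^{jd}\phi(2^j\cdot),\qquad\psi_j=\phi_{j+1}-\phi_j,\qquad w_j=2^{jd}(1+2^j|\cdot|)^{-d-1}.$$
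Let $Y$ be the Euler scheme on any deterministic grid, or the solution itself, in which case $\eta(u)=u$. Let $\mu$ be the law of $Y_1$. We claim that, uniformly in the grid,
$$\|\psi_j*\mu\|_\infty\le C_\gamma2^{-\gamma j}.\tag{20}$$
This holds for every $\gamma<1$ under (T), and for every $\gamma$ if the coefficients are smooth. By averaging, it then holds for the Poisson grid as well.

**Proof of (20) under (T).** We combine the freezing argument of Fournier and Printems [FP] with a bootstrap. Put $m_j=\|\phi_j*\mu\|_\infty$. There is a nonnegative Schwartz function, positive at $0$, with spectrum in the unit ball. Convolving with its dilates shows that every ball of radius $2^{-j}$ has $\mu$-mass at most $C2^{-jd}m_j$. Hence
$$\sup_yEw_j(y-Y_1)\le Cm_j.\tag{21}$$

Fix $\kappa\in(0,1/2)$. Put $\ell=2^{-(2-\kappa)j}$, $s=1-\ell$, and
$$\tilde Y=Y_s+\int_s^1\sigma(\eta(u)\wedge s,Y)\,dW_u.$$
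Given $\mathcal F_s$, the variable $\tilde Y$ is Gaussian with covariance at least $\ell I/K$. Since $\hat\psi_j$ is supported in $\{2^j\le|\xi|\le2^{j+2}\}$,
$$|E\psi_j(y-\tilde Y)|\le C2^{jd}\exp(-c2^{\kappa j}).$$

By (T) and BDG, $\|Y_1-\tilde Y\|_r\le C_r\ell\sqrt{\log(2/\ell)}$ for every $r$. So for every $R$, we have $|Y_1-\tilde Y|\le2^{-(2-2\kappa)j}$ outside an event of probability at most $C_R2^{-Rj}$. Outside that event,
$$|\psi_j(y-Y_1)-\psi_j(y-\tilde Y)|\le C2^{-(1-2\kappa)j}w_j(y-Y_1).$$
With $\gamma=1-2\kappa$, (21) gives $\|\psi_j*\mu\|_\infty\le C2^{-\gamma j}(1+m_j)$. It follows that $1+m_{j+1}\le(1+C2^{-\gamma j})(1+m_j)$. So $(m_j)$ is bounded, and (20) holds.

**Proof of (20) for smooth coefficients.** The estimates of Kusuoka and Stroock [KS] (see also [HRZ, Section 5]) bound all Malliavin–Sobolev norms of $Y_1$ in terms of the bounds on the coefficients and their path derivatives. These bounds do not depend on the grid.

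The linear equation for the first derivative gives $D_uY_1=\sigma(\eta(u),Y)+R_u$, with $\|R_u\|_r\le C_r\sqrt{1-u}$. So the least eigenvalue $\lambda$ of the Malliavin matrix satisfies
$$\lambda\ge\frac\delta{2K}-\int_{1-\delta}^1|R_u|^2\,du,\qquad0<\delta<1.$$
Thus $P(\lambda<\delta/(4K))\le C_r\delta^r$ for every $r$. Malliavin integration by parts [N, Section 2.1] now gives $|\hat\mu(\xi)|\le C_m(1+|\xi|)^{-m}$ for every $m$, which implies (20).

**Conclusion.** By (20), the densities exist and are uniformly bounded. Let $\omega$ be the $\mathcal W_p$ distance between the solution and the scheme. For all $x,x'$,
$$|\psi_j(x)-\psi_j(x')|\le C2^j|x-x'|\,\big(w_j(x)+w_j(x')\big).$$
Apply this under an optimal coupling. Since the densities are bounded, $\|w_j(y-Y_1)\|_{p'}\le C2^{jd/p}$, and Hölder's inequality gives
$$\|\psi_j*(\mathfrak p_n-\mathfrak p)\|_\infty\le C\min\big(2^{-\gamma j},\,2^{(1+d/p)j}\omega\big).$$
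Also $\|\phi_0*(\mathfrak p_n-\mathfrak p)\|_\infty\le C\omega$. Summing with weights $2^{\beta j}$, for $\beta<\gamma$, we obtain
$$\|\mathfrak p_n-\mathfrak p\|_{C^\beta}\le C\,\omega^{(\gamma-\beta)/(\gamma+1+d/p)}.$$
By Theorems 1 and 2, $\omega\le C(\log n)^3/n$. For the first assertion, take $p$ large and $\gamma$ close to $1$. For the second, take $\gamma$ large. ∎
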